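\documentclass[onecolumn,aps,prb]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Ec}{\mathbf{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Polylogarithmic support of all eigenfunctions in the Anderson model on a finite Bethe lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the size of the support set of eigenfunctions of the Anderson model on a finite Bethe lattice (Cayley tree) with $N$ sites. Kravtsov, Altshuler and Ioffe predicted a non-ergodic extended phase in which the support contains $N^{D_1}$ sites, with $0<D_1<1$. We prove that on the finite tree the support is only polylogarithmic in $N$. Fix any branching number $K\ge2$, any disorder strength $W>0$ and any compact energy interval inside the spectrum. With probability at least $1-N^{-p}$, \emph{every} eigenfunction in this interval has all but a fraction $\epsilon$ of its weight on at most $(C_p\ln^3N/\epsilon)^{1/\kappa}$ sites, where $\kappa>0$ does not depend on $N$. This includes the rare eigenfunctions that reach the root, at energies where the infinite lattice has absolutely continuous spectrum. Thus $D_1=0$ for each of them, and no ergodic transition occurs. The bound has the correct form: the largest Shannon entropy of an eigenfunction is of order $\ln\ln N$.
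\end{abstract}
\maketitle

\section{Introduction}

The Anderson model on a tree is a standard caricature of many-body localization \cite{BAA}, because in both problems the number of accessible states grows exponentially with distance. On the infinite Bethe lattice it has a localization transition \cite{ACAT}, and the existence of absolutely continuous spectrum is a theorem \cite{Klein,AWres}. How many sites an individual eigenfunction occupies is a separate question, which makes sense only on a finite graph.

Kravtsov, Altshuler and Ioffe \cite{KAI} studied this question with one-step replica symmetry breaking (RSB) and population dynamics. They computed the increment $\Lambda$ with which an infinitesimal imaginary part of the Green's function grows from one generation to the next. They concluded that below the Anderson transition the eigenfunctions are supported on $N^{D_1}$ sites, with $D_1=\Lambda/\ln K$. Their RSB solution reaches $D_1=1$ at a finite disorder, whereas their numerics gives $0<D_1<1$ down to the weakest disorder studied.

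For random regular graphs, other analytical and numerical work favors an ergodic delocalized phase \cite{TMS,BT18}. A mobility edge on these graphs has been established for Gaussian disorder and large degree \cite{LL}. The finite Cayley tree has remained the standard example of a non-ergodic extended phase. Multifractal statistics of amplitudes were found there at the root \cite{TM,BT18} and in the other generations \cite{STM}, and Ref.~\cite{Parisi} argued that $\Lambda<\ln K$ at every $W>0$. Earlier numerics had indicated an eigenfunction entropy proportional to the number of generations \cite{MG}.

The closest rigorous result is due to Aizenman and Warzel \cite{AWcan}. They proved pure point spectrum on the canopy graph, which is the limit of the finite tree seen from a leaf. Their proof assumes equicontinuity in energy of the mean logarithm of the Green's function, which they check for Cauchy disorder. That theorem describes the states seen from a typical site, and Ref.~\cite{STM} likewise finds localization at the leaves. It does not control exceptional families of states that form a vanishing fraction of the spectrum. The states that carry the weight of the root are expected to be such a family, and they are the natural candidates for the non-ergodic extended phase.

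The main result of this paper is that there are no such exceptions. At any positive disorder, all eigenfunctions with energy in a compact interval inside the spectrum are simultaneously concentrated on $(\ln N)^{O(1)}$ sites. We also show that some of them do need a positive power of $\ln N$ sites. This replaces the approximate formula of Ref.~\cite{KAI} by an exact answer for the support set on the finite tree, and the answer contradicts the prediction $D_1>0$. It is compatible with multifractal amplitudes at a fixed site, as we explain in Section~\ref{sec:disc}.

The physical picture behind the result is the freezing of a directed polymer \cite{DS}, applied to this model in Refs.~\cite{KAI,BT20}. A free energy computation, however, concerns a typical sample at one energy. To control all eigenfunctions we need an estimate whose failure probability is smaller than any fixed power of $1/N$. We obtain it by a comparison argument. Apart from a negligible contribution, a site with very small amplitude lies below a short and improbable stretch of the tree. Subtrees below such stretches carry much less weight than subtrees below typical stretches, and the latter carry at most the total weight.

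The paper is organized as follows. Section~\ref{sec:supp} defines the support set, and Section~\ref{sec:model} gives the model and the theorems. Section~\ref{sec:rec} introduces the recursion at real energy. In Section~\ref{sec:lyap} we bound the Lyapunov exponent, with no equicontinuity assumption. Section~\ref{sec:path} describes the weight along a path. The comparison argument is in Section~\ref{sec:small}, and Section~\ref{sec:eig} transfers it to eigenfunctions. Section~\ref{sec:lower} proves the lower bound. Sections~\ref{sec:disc} and \ref{sec:conc} discuss and summarize the results. Two Appendices contain the proofs of auxiliary estimates.

\section{Support set and fractal dimensions}\label{sec:supp}

Let $\psi$ be a real normalized wave function. Following Refs.~\cite{sset,KAI}, its support set volume $M_\epsilon(\psi)$ is the least number of sites that carry weight at least $1-\epsilon$. Its Shannon and R\'enyi entropies are
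\[
S_1(\psi)=-\sum_y\psi(y)^2\ln\psi(y)^2,\qquad
S_q(\psi)=\frac{1}{1-q}\ln\sum_y|\psi(y)|^{2q}.
\]
The fractal dimension $D_q$ is the limit of $S_q/\ln N$. A multifractal extended state has $M_\epsilon\sim N^{D_1}$ with $0<D_1<1$. We control these quantities through the total weight of small amplitudes,
\begin{equation}
Q_\psi(x)=\sum_{y:\ \psi(y)^2\le x}\psi(y)^2 .
\end{equation}

\section{The model and the results}\label{sec:model}

Consider a rooted tree whose leaves are all at distance $n$ from the root $o$. The root has $K$ or $K+1$ children, and every other site that is not a leaf has $K\ge2$ children. The number of sites obeys $K^n\le N\le4K^n$. The Hamiltonian is
\begin{equation}
H=\sum_u\varepsilon_u|u\rangle\langle u|+\sum_{\langle uv\rangle}\big(|u\rangle\langle v|+|v\rangle\langle u|\big).
\end{equation}
The energies $\varepsilon_u$ are independent, with a common density $F$. We assume that $F(\varepsilon)\le \mathrm{const}/(1+\varepsilon^2)$, and that $F$ is bounded away from zero on each compact subset of some open interval $J$. We fix a compact interval of positive length
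\[
I\subset J+(-2\sqrt K,2\sqrt K).
\]
For the box distribution of width $W$ used in Ref.~\cite{KAI}, $I$ is any compact interval in the interior of the spectrum, $|E|<2\sqrt K+W/2$. For Gaussian or Cauchy disorder $I$ is arbitrary.

Constants $c,C>0$ depend only on $K$, $F$ and $I$, and may change from line to line.

\begin{theorem}\label{t1}
There is $\kappa\in(0,1)$, depending only on $K,F,I$, with the following property. For every $p>0$ there is $C_p$ such that, with probability at least $1-N^{-p}$, every normalized eigenfunction $\psi$ of $H$ with eigenvalue in $I$ satisfies
\begin{equation}\label{main}
Q_\psi(x)\le C_p(\ln N)^3\,x^\kappa\qquad\text{for all }x>0 .
\end{equation}
\end{theorem}

\begin{corollary}
On the same event, every such eigenfunction obeys
\[
M_\epsilon(\psi)\le\Big(\frac{C_p\ln^3N}{\epsilon}\Big)^{1/\kappa},\qquad
S_q(\psi)\le\frac3\kappa\ln\ln N+C_{p,q}\quad(q>1-\kappa).
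\]
In particular $D_q=0$ for all $q>1-\kappa$.
\end{corollary}

\begin{proof}
Fewer than $1/x$ sites have $\psi^2>x$. Choosing $x$ so that the right side of (\ref{main}) equals $\epsilon$ gives the first bound. For $1-\kappa<q<1$,
\[
\sum_y|\psi(y)|^{2q}=1+(1-q)\int_0^1x^{q-2}Q_\psi(x)\,dx\le C_{p,q}(\ln N)^{3(1-q)/\kappa},
\]
by (\ref{main}) and $Q_\psi\le1$. Larger $q$ follow because $S_q$ is non-increasing in $q$.
\end{proof}

\begin{theorem}\label{t2}
With probability tending to one as $N\to\infty$, some eigenfunction with eigenvalue in $I$ has $M_{1/4}(\psi)\ge(\ln N)^{1/9}$ and $S_1(\psi)\ge\frac1{36}\ln\ln N$.
\end{theorem}

Thus the largest Shannon entropy in $I$ lies between two constant multiples of $\ln\ln N$.

\section{Abou-Chacra--Thouless--Anderson equations at real energy}\label{sec:rec}

The \emph{height} $h(u)$ of a site is $n$ minus its distance from the root. We write $\bar u$ for its parent and $T_u$ for the subtree formed by $u$ and its descendants. For $u\ne o$ we have $|T_u|\le2K^{h(u)}$.

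Fix a real energy $E\in I$. The Green's functions $G_u=\langle u|(E-H_{T_u})^{-1}|u\rangle$ obey
\begin{equation}\label{rec}
G_u=\frac1{E-\varepsilon_u-\sum_{v:\,\bar v=u}G_v}.
\end{equation}
For $u\neq o$ they are almost surely finite and non-zero. Let $p_h$ be the density of $G_u$ at height $h$. We never assume that $p_h$ converges as $h\to\infty$.

\begin{lemma}\label{lC}
There is $h_0$ such that, uniformly in $E\in I$,
\[
p_h(g)\le\frac C{1+g^2}\quad(h\ge0),\qquad p_h(g)\ge\frac c{1+g^2}\quad(h\ge h_0).
\]
\end{lemma}

The proof is in Appendix~\ref{appA}.

Define $\varphi(o)=1$ and $\varphi(u)=G_u\varphi(\bar u)$. This function solves the Schr\"odinger equation at every site except the root. We use the notation
\[
m(u)=\sum_{y\in T_u}\varphi(y)^2,\qquad Z=m(o),
\]
and, for $u\ne o$,
\[
\Phi(u)=\big(\varphi(u),\varphi(\bar u)\big),\qquad r(u)=|\Phi(u)|^2,\qquad X(u)=K^{h(u)}r(u).
\]
If $v$ is a child of $u\ne o$, then
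\begin{equation}\label{tm}
\Phi(v)=M(U)\Phi(u),\qquad M(U)=\begin{pmatrix}U&-1\\1&0\end{pmatrix},\qquad
U=E-\varepsilon_u-\sum_{v'\ne v,\ \bar v'=u}G_{v'} .
\end{equation}
Here $\det M=1$ and $\|M^{\pm1}\|\le1+|U|$. Along a descending path the effective energies $U$ are independent, since they involve disjoint sets of sites.

The density of $U$ is at most $C/(1+U^2)$, by Lemma~\ref{lC} and the convolution bound in Appendix~\ref{appA}. It is at least $c/(1+U^2)$ when $h(u)>h_0$. To see this, single out one $G_{v'}$ and restrict the sum of the other terms to a bounded interval of probability at least $1/2$.

\section{Lyapunov exponent}\label{sec:lyap}

Put $\gamma_h=-\Ex\ln|G_u|$ for $h(u)=h$. The next lemma says that the Lyapunov exponent exceeds its clean value $\frac12\ln K$, uniformly over energies and over stretches of generations.

\begin{lemma}\label{lL}
There is $\delta\in(0,1]$ such that for all $E\in I$, $h\ge h_0$ and $\ell\ge1$,
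\begin{equation}
2\sum_{k=1}^{\ell}\gamma_{h+k}\ge\ell(\ln K+3\delta)-C .
\end{equation}
\end{lemma}

The use of current conservation and of the strict inequality between arithmetic and geometric means comes from Refs.~\cite{ASW,AWcan}. The link between real and complex recursions through Cauchy variables is classical \cite{MD}. Lemma~\ref{lC} lets us use this link at a fixed real energy, for any $F$ in our class.

\begin{proof}
Recall that the Cauchy law with parameter $\zeta$, $\Im\zeta\ge0$, has center $\operatorname{Re}\zeta$ and width $\Im\zeta$. Under independent sums and the maps $g\mapsto1/(a-g)$ with real $a$, Cauchy variables remain Cauchy, and their parameters undergo the same operations. The mean of $\ln|g|$ under this law is $\ln|\zeta|$.

By Lemma~\ref{lC}, $p_h$ is a mixture of the standard Cauchy density, with a fixed weight $q\in(0,1)$, and another density $\tilde p$. At each site of height $h$ set independently $\zeta=i$ with probability $q$, and otherwise draw a real $\zeta$ from $\tilde p$. Run (\ref{rec}) upward to define $\zeta_u$.

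Replacing each input $i$ by an independent standard Cauchy variable recovers the true $G_u$. Conditionally on everything else, $G_u$ is then Cauchy with parameter $\zeta_u$. Hence, at height $h+k$,
\begin{equation}\label{logs}
\Ex\ln|\zeta_u|=-\gamma_{h+k},\qquad \Ex\ln^2|\zeta_u|\le\Ex\ln^2|G_u|\le C .
\end{equation}

The imaginary parts $Y_u=\Im\zeta_u$ satisfy $Y_u=|\zeta_u|^2\sum_{\bar v=u}Y_v$. At height $h+k$ they vanish with probability $q_k=(1-q)^{K^k}$. Let $L_k=\Ex[\ln Y_u\mid Y_u>0]$. These numbers are finite by induction, and $L_0=0$. Also $L_k\le C$, by (\ref{logs}) and $Y_u\le|\zeta_u|$. By the Cauchy--Schwarz inequality,
\[
\Ex\big[\ln|\zeta_u|^2\mid Y_u>0\big]\ge-2\gamma_{h+k}-C\sqrt{q_k}.
\]

Now condition on the non-empty set of children with $Y_v>0$. Their values are independent, and each has mean logarithm $L_{k-1}$. So the conditional mean of $\ln\sum_vY_v$ is at least $L_{k-1}$. If the set contains all $K$ children, this mean equals $L_{k-1}+\ln K+\Delta_k$, where
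\[
\Delta_k=\Ex\Big[\ln\Big(\frac1K\sum_vY_v\Big)-\frac1K\sum_v\ln Y_v\ \Big|\ \text{all }Y_v>0\Big]\ge0 .
\]
That case has conditional probability at least $1-Kq_{k-1}$.

We claim that $\Delta_k\ge3\delta$ for $k\ge2$, with a uniform $\delta>0$. For a child $v$,
\[
Y_v=\frac{\Im\Sigma}{|E-\varepsilon_v-\Sigma|^2},
\]
where $\Sigma$ is the sum of $\zeta$ over its children. The condition $Y_v>0$ does not involve $\varepsilon_v$. By (\ref{logs}), $|\Sigma|\le R$ with conditional probability at least $1/2$, for a uniform $R$. Choose $R'$ with $\Pb(|\varepsilon_v|>R')\le1/4$.

Given such a $\Sigma$, the values $|\varepsilon_v|\le R'$ for which $\ln Y_v$ is within $\eta\le1$ of a prescribed number have Lebesgue measure at most $C\sqrt\eta$. Indeed, they confine $(E-\varepsilon_v-\operatorname{Re}\Sigma)^2$ to an interval of length $C\eta$. Thus, for a small fixed $\eta$, two children have $|\ln Y_v-\ln Y_{v'}|>\eta$ with probability at least $1/4$. On that event the quantity averaged in $\Delta_k$ is bounded below by a positive function of $\eta$ and $K$. This proves the claim.

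It follows that for $k\ge2$,
\[
L_k-L_{k-1}\ge-2\gamma_{h+k}+\ln K+3\delta-C\sqrt{q_{k-1}} .
\]
For $k=1$ the same holds with an extra constant error. Sum over $k$, using $L_\ell\le C$ and $\sum_k\sqrt{q_k}<\infty$.
\end{proof}

\section{Distribution of the weight along a path}\label{sec:path}

For $j<n$ let $\F_j$ be generated by the energies at heights above $j$ and the Green's functions at height $j$. These $\sigma$-fields increase as $j$ decreases, and $\F_j$ determines $\Phi(u)$ at all heights $\ge j$. Given $\F_j$, the subtrees $T_u$ with $h(u)=j$ are independent, each conditioned only on its own $G_u$.

Let $\theta\in[0,\pi)$ be the direction of $\Phi(u)$, so that $\cot\theta=G_u$. At height $h$ its density is $\nu_h(\theta)=(1+g^2)p_h(g)$, with $g=\cot\theta$. Lemma~\ref{lC} gives $\nu_h\le C$, and $\nu_h\ge c$ for $h\ge h_0$.

The ratio $\mu=m(w)/r(w)$ depends only on the energies in $T_w$. For $h(w)=k$ define
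\[
\omega_k(\theta,z)=\nu_k(\theta)\,\Ex\big[\mu\,\one\{\mu\le z\}\mid G_w=\cot\theta\big].
\]
The only property of $\omega_k$ that matters below is that it is non-decreasing in $z$.

Fix $u\ne o$ at height $j$ and a descendant $w$ at height $k=j-\ell$. We write $\Ec$ for the average over the \emph{free chain}
\[
\Phi_0=\Phi(u),\qquad\Phi_i=M(U_i)\Phi_{i-1}\quad(1\le i\le\ell).
\]
Here the $U_i$ are independent and have the unconditioned laws of the effective energies at heights $j,\dots,k+1$. Put $r_i=|\Phi_i|^2$ and let $\theta_i$ be the direction of $\Phi_i$. The following change of measure is a version of the spine construction for branching processes \cite{LPP}.

\begin{lemma}\label{lS}
For any non-negative function $\Psi$ of the vectors $\Phi$ on the path from $u$ to $w$, and any $\tau>0$,
\begin{align}
\Ex[r(w)\Psi\mid\F_j]&=\frac{r_0}{\nu_j(\theta_0)}\,\Ec[\nu_k(\theta_\ell)\Psi],\label{sp1}\\
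\Ex[m(w)\one\{m(w)\le\tau\}\Psi\mid\F_j]&=\frac{r_0}{\nu_j(\theta_0)}\,\Ec[\omega_k(\theta_\ell,\tau/r_\ell)\Psi].\label{sp2}
\end{align}
\end{lemma}

\begin{proof}
In the original measure, the direction $\theta_\ell$ of $\Phi(w)$ is independent of the $U_i$ and has density $\nu_k$. For fixed $U_i$, the map $\theta_0\mapsto\theta_\ell$ is induced by a matrix of determinant one, so its derivative is $r_0/r_\ell$. The joint density of $(U_1,\dots,U_\ell,\theta_0)$ is therefore the product of the densities of the $U_i$, multiplied by $\nu_k(\theta_\ell)r_0/r_\ell$. Division by $\nu_j(\theta_0)$ gives (\ref{sp1}). For (\ref{sp2}), first condition on $\F_k$.
\end{proof}

Summing (\ref{sp1}) over $w$, with $\Psi=1$, gives
\begin{equation}\label{ann}
\Ex[m(u)\mid\F_j]\le CX(u)\qquad(j\ge h_0).
\end{equation}

We need three properties of the free chain. Their proofs are in Appendix~\ref{appB}.

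\begin{lemma}\label{lF}
There are $s\in(0,1/2)$ and $B>0$ such that the following bounds hold. They are uniform in $E\in I$, in $k\ge h_0$, in $\Phi_0=(x,y)$ with $x\ne0$, and in the non-negative functions $\omega$ and $\Psi$:
\begin{align}
\Ec\big[\omega(\theta_\ell)\,(K^\ell r_0/r_\ell)^s\big]&\le Ce^{-s\delta\ell}\int_0^\pi\omega\,d\theta&&(\ell\ge2),\label{Fa}\\
\Ec\big[\omega(\theta_\ell)\,\one\{r_\ell\le e^{B\ell}r_0\}\big]&\ge c\int_0^\pi\omega\,d\theta&&(\ell\ge3),\label{Fb}\\
\Ec\big[\Psi(\lambda\Phi_2)\,\one\{2\lambda|\Phi_2|\le|x|\}\big]&\le C\lambda^{-3}\,\Ec[\Psi(\Phi_2)]&&(\lambda\ge1).\label{Fc}
\end{align}
\end{lemma}

By (\ref{Fa}), $X$ typically grows as one descends the tree. Stretches along which it fails to grow are the improbable stretches mentioned in the Introduction.

\section{Total weight of small amplitudes}\label{sec:small}

\begin{proposition}
There are constants $b_0$ and $D$ with the following property. Let $E\in I$, $\sigma>0$, $t\ge1$, and let $b\ge b_0$ be an integer. Outside an event of probability at most $CNe^{-t}$, the inequality $Z\le2\sigma$ implies
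\begin{equation}\label{prop}
\sum_{y:\ \varphi(y)^2\le\sigma e^{-Db}}\varphi(y)^2\le C\sigma n^2t\,e^{-cb}.
\end{equation}
For $b>n-h_0-3$ no exceptional event is needed.
\end{proposition}

The proof compares conditional means, and then uses the following concentration bound.

\begin{lemma}\label{lK}
Let $(A_u,\tilde A_u)$ be independent pairs with values in $[0,\eta]^2$. Suppose that $\Ex A_u\le a\,\Ex\tilde A_u$ for all $u$, where $a\le1$. With probability at least $1-2e^{-t}$,
\[
\sum_uA_u\le3a\sum_u\tilde A_u+4\eta t .
\]
\end{lemma}

\begin{proof}
By convexity,
\[
\Ex e^{A_u/\eta}\le e^{(e-1)\Ex A_u/\eta},\qquad \Ex e^{-\tilde A_u/\eta}\le e^{-(1-1/e)\Ex\tilde A_u/\eta}.
\]
By Markov's inequality, each of the bounds
\[
\sum A_u\le(e-1)\sum\Ex A_u+\eta t,\qquad (1-1/e)\sum\Ex\tilde A_u\le\sum\tilde A_u+\eta t
\]
fails with probability at most $e^{-t}$. Combining them proves the lemma.
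\end{proof}

\subsection{Scales and definitions}

Introduce five decreasing thresholds:
\[
\tau_0=\sigma(eK)^{-b},\quad
\tau_1=\tau_0e^{-(B+2)b},\quad
\tau_2=\tau_1e^{-b},\quad
\tau_3=\tfrac12\tau_2e^{-b}K^{-b-h_0},\quad
\tau_4=\tau_3(eK)^{-b}.
\]
Choose $D$ so that $\tau_4\ge\sigma e^{-Db}$ for all $b\ge1$. Call $y$ \emph{small} if $\varphi(y)^2\le\tau_4$. It suffices to bound the total weight of small sites.

If $b>n-h_0-3$, this weight is at most $N\tau_4\le C\sigma e^{-b}$. So assume $b\le n-h_0-3$. We take $b_0\ge4$ large enough that the ratios $a$ used below are at most one.

We use the following terms.
\begin{itemize}
\item A site $w$ is \emph{heavy} if $m(w)>\tau_1$ or if it is within distance $2$ of the root. Otherwise it is \emph{light}. Descendants of light sites are light.
\item A site $w\ne o$ is \emph{faint} if $X(w)\le\tau_2$.
\item A site $w$ of height at least $h_0$, at distance at least $3$ from the root, is \emph{steep} if $X(\bar w)>e^{b/4}X(w)$.
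\item Let $4\le\ell\le b$. A site $w$ of height at least $h_0$ is \emph{$\ell$-slow} if its $\ell$-th ancestor $u$ is not the root and
\[
b-\ell\le\ln\frac{X(u)}{X(w)}\le2b .
\]
\end{itemize}

\subsection{Subtrees below improbable stretches}

Fix $\ell$ and a height $j<n$ with $k=j-\ell\ge h_0$. For $u$ at height $j$, sum over its descendants $w$ at height $k$:
\[
A_u=\sum_wm(w)\one\{m(w)\le\tau_1,\ w\text{ is $\ell$-slow}\},\qquad
\tilde A_u=\sum_wm(w)\one\{m(w)\le\tau_0\}.
\]
Both are at most $K^b\tau_0=\sigma e^{-b}$, and $\sum_u\tilde A_u\le Z$. We compare their conditional means by (\ref{sp2}). The prefactor $K^\ell r_0/\nu_j(\theta_0)$ is the same in both. Put
\[
\bar\omega(\theta)=\omega_k(\theta,\tau_1e^{2b}/r_0).
\]

Note that $X(u)/X(w)=K^\ell r_0/r_\ell$. If $w$ is $\ell$-slow, then $r_\ell\ge r_0e^{-2b}$ and $K^\ell r_0/r_\ell\ge e^{b-\ell}$. By monotonicity of $\omega_k$ and (\ref{Fa}),
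\[
\Ec\big[\omega_k(\theta_\ell,\tau_1/r_\ell)\one\{\text{$\ell$-slow}\}\big]
\le Ce^{-s(b-\ell)-s\delta\ell}\int\bar\omega\le Ce^{-s\delta b}\int\bar\omega .
\]
On the other hand, $r_\ell\le e^{B\ell}r_0$ implies $\tau_0/r_\ell\ge\tau_1e^{2b}/r_0$. So (\ref{Fb}) gives
\[
\Ec[\omega_k(\theta_\ell,\tau_0/r_\ell)]\ge c\int\bar\omega .
\]
The unknown integral cancels, and we obtain
\[
\Ex[A_u\mid\F_j]\le Ce^{-s\delta b}\,\Ex[\tilde A_u\mid\F_j].
\]

For steep sites use the same sums with $\ell=2$, replacing ``$\ell$-slow'' by ``steep''. Let $u$ be the grandparent of a steep site $w$. Since $r(\bar w)\le r(w)+\varphi(u)^2$, we have
\[
\varphi(u)^2\ge(e^{b/4}/K-1)\,r(w)\ge4\lambda^2r(w),\qquad\lambda=e^{b/16},
\]
provided $b_0$ is large. Apply (\ref{Fc}) to $\Psi(\Phi)=\omega_k(\theta,\lambda^2\tau_1/|\Phi|^2)$, and note that $\lambda^2\tau_1\le\tau_0$. This gives
\[
\Ex[A_u\mid\F_j]\le C\lambda^{-3}\,\Ex[\tilde A_u\mid\F_j].
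\]

Now apply Lemma~\ref{lK}, conditionally on $\F_j$, for each of the at most $n^2$ choices of $j$ and $\ell$. Outside probability $2n^2e^{-t}$, and when $Z\le2\sigma$,
\begin{equation}\label{E1}
\sum_{\substack{w\ \text{light, and steep or}\\ \ell\text{-slow for some }\ell}}m(w)\le C\sigma n^2t\,e^{-cb}.
\end{equation}

\subsection{Sites far from the leaves}

For $u$ at a height $j$ with $h_0+b\le j<n$, put
\[
A_u=r(u)\one\{r(u)\le\tau_1\},\qquad\tilde A_u=\sum_wr(w)\one\{r(w)\le\tau_0\},
\]
where $w$ now runs over the $K^b$ descendants $b$ generations below $u$. Both are at most $\sigma e^{-b}$, and $\sum_u\tilde A_u\le(K+2)Z$.

Use (\ref{sp1}), and (\ref{Fb}) with $\omega=\nu_{j-b}$. They give $\Ex[\tilde A_u\mid\F_j]\ge cK^bA_u$. By Lemma~\ref{lK}, outside probability $2ne^{-t}$ and when $Z\le2\sigma$,
\begin{equation}\label{E2}
\sum_{u\ne o:\ h(u)\ge h_0+b}r(u)\one\{r(u)\le\tau_1\}\le C\sigma nt\,e^{-cb}.
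\end{equation}

\subsection{Faint clusters}

For $u\ne o$ let $\mathcal C(u)$ be the set of $y\in T_u$ such that the whole path from $u$ to $y$ is faint. It is empty if $u$ is not faint. Put
\[
S(u)=\sum_{y\in\mathcal C(u)}\varphi(y)^2,\qquad g(u)=\Ex[S(u)\mid\F_{h(u)}].
\]
Then $g(u)\le C\tau_2$. For $h(u)\ge h_0$ this follows from (\ref{ann}). For $h(u)<h_0$ it holds because $\mathcal C(u)$ has boundedly many sites, each of weight at most $\tau_2$.

Consider the martingale $S^{(j)}=\Ex[S(u)\mid\F_j]$, for $j=h(u),\dots,0$. It ends at $S^{(0)}=S(u)$. Given $\F_j$, the variable $S^{(j-1)}$ is the sum of a known non-negative term and of the independent terms
\[
\varphi(v)^2+\sum_{\bar v'=v}g(v'),\qquad v\in\mathcal C(u),\ h(v)=j .
\]
Each of these has mean $g(v)$ and lies in $[0,\eta]$, where $\eta=C\tau_2$. For $0\le\lambda\eta\le1$, convexity gives
\[
\Ex\big[e^{\lambda S^{(j-1)}}\mid\F_j\big]\le e^{\lambda(1+\lambda\eta)S^{(j)}} .
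\]

Iterate this bound starting from $\lambda=1/(3n\eta)$. Each step multiplies $\lambda$ by at most $1+1/n$, so $\lambda$ stays below $1/(n\eta)$. Hence $\Ex\exp[S(u)/(3n\eta)]\le e$. A union bound shows that, outside probability $Ne^{-t}$,
\begin{equation}\label{E3}
S(u)\le Cnt\,\tau_2\qquad\text{for all }u\ne o .
\end{equation}

\subsection{Counting the small sites}

Assume $Z\le2\sigma$ and (\ref{E1})--(\ref{E3}). Subtrees of the same height are disjoint, so there are at most $Cn\sigma/\tau_1$ heavy sites. Put $h_1=h_0+b$. Assign each small site $y$ to the first of the following classes that applies.

\begin{enumerate}
\item \emph{The site $y$ is heavy.} These sites have total weight at most $Cn\sigma\tau_4/\tau_1\le Cn\sigma e^{-b}$.

\item \emph{An ancestor within distance $h_1+1$ of $y$ has $\varphi^2>\tau_3$.} There are at most $2\sigma/\tau_3$ such ancestors. Each has at most $CK^b$ descendants within that distance. The total weight is at most $CK^b\sigma\tau_4/\tau_3=C\sigma e^{-b}$.

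\item \emph{The height of $y$ is at least $h_1$.} Then $r(y)\le2\tau_3\le\tau_1$, so the total weight is bounded by (\ref{E2}).

\item \emph{The path from $y$ to its highest light ancestor $u$ (possibly $y$ itself) is faint.} Then $y\in\mathcal C(u)$. The site $u$ has a heavy parent, so there are at most $Cn\sigma/\tau_1$ possibilities for it. By (\ref{E3}) the total weight is at most $Cn^2t\sigma\tau_2/\tau_1=Cn^2t\sigma e^{-b}$.

\item \emph{All other small sites.} We show that each lies in one of the subtrees counted in (\ref{E1}).
\end{enumerate}

Let $y$ be in class 5. Let $w_0$ be its ancestor at height $h_1$, and let $w_i$ be the $i$-th ancestor of $w_0$. Since $y$ is not in class 2, all sites on the path from $y$ to $w_0$ satisfy
\[
X\le2\tau_3K^{h_1}=\tau_2e^{-b}.
\]
Since $y$ is not in class 4, there is a first $i\ge1$ for which $w_i$ is not faint, and this $w_i$ is light. So $w_0,\dots,w_i$ are all light, and $X(w_i)/X(w_0)>e^b$.

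If one of $w_0,\dots,w_{i-1}$ is steep, we are done. Otherwise $\ln X$ rises by at most $b/4$ in each upward step. Put
\[
R_\ell=\ln\frac{X(w_i)}{X(w_{i-\ell})}\qquad(1\le\ell\le i).
\]
These numbers are positive, because $w_{i-\ell}$ is faint and $w_i$ is not. Take the least $\ell$ for which $R_\ell\ge b$ or $\ell=b$. It exists because $R_i>b$. The bound on the steps gives $4\le\ell\le b$ and $R_\ell\le5b/4$. In either case $R_\ell\ge b-\ell$. Hence $w_{i-\ell}$ is a light, $\ell$-slow ancestor of $y$.

Adding the five contributions gives (\ref{prop}). The three exceptional events have total probability at most $CNe^{-t}$. This proves the Proposition.\hfill$\square$

\section{From fixed energy to all eigenfunctions}\label{sec:eig}

We now prove Theorem~\ref{t1}. Since $Q_\psi(x)\le\min(1,Nx)$, any bounded range of $N$ can be absorbed into $C_p$. So we take $N$ large.

Almost surely no eigenfunction of $H$, or of its restriction to a connected subtree, vanishes at any site. Indeed, otherwise some zero $z$ has a non-zero neighbor, and the equation at $z$ forces a second one. Two components of the tree with $z$ removed then share an eigenvalue. This has probability zero, since the components are independent and a fixed energy is almost surely not an eigenvalue.

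Consequently the spectrum is simple. Moreover, no eigenvalue of $H$ is an eigenvalue of a component of the tree with a site $z$ removed. If $\psi$ and $\chi$ were the two eigenfunctions, pairing their equations would give $\psi(z)\chi(v)=0$, where $v$ is the neighbor of $z$ in that component.

Let $\varphi^{z,E}$ solve the Schr\"odinger equation at all sites except $z$, with $\varphi^{z,E}(z)=1$. It does not depend on $\varepsilon_z$, and $\varphi^{o,E}=\varphi$. It is an eigenfunction exactly when
\[
\varepsilon_z=\varepsilon^*(E):=E-\sum_{v\sim z}\varphi^{z,E}(v).
\]
Each $\varphi^{z,E}(v)$ here is the diagonal Green's function at $v$ of the component containing $v$. Differentiation gives $d\varepsilon^*/dE=\|\varphi^{z,E}\|^2$, which equals $1/\psi(z)^2$ for the normalized eigenfunction.

Now change variables from $\varepsilon_z$ to $E$, as is standard in one dimension \cite{KS,RV}. For any $\Psi\ge0$ that is invariant under rescaling of its argument, we obtain
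\begin{equation}\label{avg}
\Ex\sum_{a:\,E_a\in I}\psi_a(z)^2\,\Psi(\psi_a)\le\|F\|_\infty\int_I\Ex\,\Psi(\varphi^{z,E})\,dE ,
\end{equation}
where $E_a$ and $\psi_a$ are the eigenvalues and normalized eigenfunctions of $H$.

We first exclude extremely small amplitudes at the root. Apply the matrices (\ref{tm}) along the path from $o$ to $z$, starting from the vector $(\varphi^{z,E}(o),0)$. This gives
\[
1\le|\varphi^{z,E}(o)|\prod_i(1+|U_i|).
\]
There are at most $n$ independent factors, each with $\Ex(1+|U_i|)^{1/2}\le C$. So for $L>1$,
\[
\Pb\big(\varphi^{z,E}(o)^2<N^{1-L}\big)\le C^nN^{-(L-1)/4}.
\]
Every eigenfunction has a site with $\psi(z)^2\ge1/N$. Summing (\ref{avg}) over $z$ therefore shows that the expected number of eigenfunctions in $I$ with $\psi(o)^2<N^{-L}$ is at most $CN^2C^nN^{-(L-1)/4}$. Choose $L=L(p)$ so that this is at most $N^{-p}/2$.

Next fix $E$. Apply the Proposition for all $b_0\le b\le n$ and all $\sigma=1,2,4,\dots$ up to $N^L$. The exceptional probabilities add up to at most $CLn^2Ne^{-t}$.

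Outside these events suppose that $Z\le N^L$, and choose $\sigma$ with $\sigma\le Z<2\sigma$. Given $x$, take $b=\lfloor D^{-1}\ln(1/2x)\rfloor$. If $b\ge b_0$, then (\ref{prop}) gives
\begin{equation}\label{fixedE}
Q_{\varphi/\sqrt Z}(x)\le Cn^2t\,x^\kappa,\qquad\kappa=\min(c/D,1/2).
\end{equation}
For $b<b_0$ the same bound is trivial, after increasing $C$.

Finally use (\ref{avg}) with $z=o$. The expected number of eigenfunctions in $I$ that have $\psi(o)^2\ge N^{-L}$ and violate the bound in (\ref{fixedE}) is at most $CLn^2N^{L+1}e^{-t}$. This is below $N^{-p}/2$ if $t$ is a large enough multiple of $\ln N$. Since $n\le C\ln N$, Theorem~\ref{t1} follows.\hfill$\square$

\section{Eigenfunctions with growing support}\label{sec:lower}

To prove Theorem~\ref{t2} we find two adjacent, almost clean subtrees in close resonance. A combination of their radial states then decouples from the rest of the tree.

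\subsubsection*{The radial state}

By Bertrand's postulate we can choose $k$ such that $k+2$ is prime and
\[
c(\ln N)^{1/4}\le K^k\le(\ln N)^{1/2}.
\]
Fix $\varepsilon_*\in J$ and $\alpha_*\in(0,\pi)$ such that $\varepsilon_*+2\sqrt K\cos\alpha_*$ is in the interior of $I$. Let $\alpha$ be the multiple of $\pi/(k+2)$ nearest to $\alpha_*$.

On a subtree of height $k$, the adjacency matrix decomposes into chains with hopping $\sqrt K$. One chain, the radial one, has $k+1$ sites, and all the others are shorter. A chain of $j$ sites has eigenvalues $2\sqrt K\cos(\pi l/(j+1))$, $1\le l\le j$. Because $k+2$ is prime, the eigenvalue $2\sqrt K\cos\alpha$ is simple and is separated from all others by at least $ck^{-2}$. At depth $d$ its eigenfunction is
\[
f=\sqrt{\frac2{k+2}}\;K^{-d/2}\sin\big((d+1)\alpha\big).
\]
The weight of a generation is symmetric under $d\to k-d$. Hence at least half of the weight is on sites with $f^2\le K^{-k/2}$.

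\subsubsection*{Resonant pairs}

For each site $u$ of height $k+1$, select two children $v_1,v_2$. Suppose that all energies in $T_{v_1}\cup T_{v_2}$ are within $k^{-3}$ of $\varepsilon_*$. This has probability at least $(ck^{-3})^{4K^k}=N^{-o(1)}$.

Each of the two subtrees then has an eigenvalue $\lambda_i$ within $k^{-3}$ of $\varepsilon_*+2\sqrt K\cos\alpha$, isolated by a gap $ck^{-2}$. Its eigenfunction satisfies $\|f_i-f\|=O(1/k)$. In particular $f_i(v_i)^2\ge c/k$.

Call $u$ \emph{resonant} if, in addition, $|\lambda_1-\lambda_2|\le N^{-2/3}$. Conditionally, $\lambda_1$ and $\lambda_2$ are independent, identically distributed, and confined to an interval of length less than one. So the additional condition has probability at least $N^{-2/3}/2$. The number of resonant sites is thus binomial, with mean at least $N^{1/3-o(1)}$.

\subsubsection*{Decoupling}

Condition on the energies in the two subtrees of a resonant $u$. On the interval between $\lambda_1$ and $\lambda_2$, the function $G_{v_1}(E)+G_{v_2}(E)$ decreases from $+\infty$ to $-\infty$. Its slope has modulus at least $cN^{4/3}/k$. Let $E_*$ be its zero.

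Let $H_{\rm out}$ be the restriction of $H$ to the complement of $\{u\}\cup T_{v_1}\cup T_{v_2}$. Let $G_{\rm out}(E)$ be the sum of its diagonal Green's functions at the remaining neighbors of $u$. Both are independent of $E_*$.

We use three standard consequences of the bounded density \cite{AWbook}. The mean number of eigenvalues in an interval is at most $N\|F\|_\infty$ times its length. A diagonal Green's function obeys $\Pb(|G|>R)\le C/R$ at real energy, and $\Ex|\Im G|\le\pi\|F\|_\infty$ at complex energy.

Set $\beta=1/20$ and $\eta=N^{-1-\beta}$. With conditional probability at least $1-CN^{-\beta}$,
\[
\operatorname{dist}(E_*,\operatorname{spec}H_{\rm out})\ge\eta,\qquad
|\varepsilon_u|+|G_{\rm out}(E_*)|\le N^\beta,\qquad
|\Im G_{\rm out}(E_*+i\eta)|\le N^\beta/2 .
\]
By the spectral representation, the first and third bounds give $|G'_{\rm out}(E_*)|\le N^{1+2\beta}$. Hence for $|E-E_*|\le\eta/2$,
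\[
|G'_{\rm out}(E)|\le4N^{1+2\beta},\qquad|E-\varepsilon_u-G_{\rm out}(E)|\le CN^\beta .
\]

On the part of this interval between $\lambda_1$ and $\lambda_2$, the function $G_{v_1}+G_{v_2}$ takes all values of modulus up to $cN^{1/3-\beta}/k$. This is much larger than $N^\beta$. So the eigenvalue equation
\[
E-\varepsilon_u-G_{\rm out}(E)=G_{v_1}(E)+G_{v_2}(E)
\]
has a solution there. It lies in $I$ for large $N$.

Normalize the eigenfunction by $\psi(u)=1$. Its weight outside the two subtrees is $1+|G_{\rm out}'(E)|\le CN^{1.1}$. On $T_{v_i}$ it equals $f_i(v_i)f_i/(E-\lambda_i)$, up to a vector of norm $O(k^2)$. This main term has squared norm at least $cN^{4/3}/k$. The normalized eigenfunction is therefore within $o(1)$ in norm of a vector $a_1f\oplus a_2f$, with $a_1^2+a_2^2=1$.

It follows that any set of at most $(\ln N)^{1/9}$ sites carries weight at most
\[
\tfrac12+(\ln N)^{1/9}K^{-k/2}+o(1)<\tfrac34 .
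\]
So $M_{1/4}\ge(\ln N)^{1/9}$. Also, the sites with $\psi^2\le(\ln N)^{-1/9}$ carry weight at least $1/4$, which gives $S_1\ge\frac1{36}\ln\ln N$.

With probability tending to one, the number of resonant sites is at least half of its mean. The expected number of resonant sites at which the decoupling bounds fail is at most $CN^{-\beta}$ times that mean. By Markov's inequality, some resonant site succeeds with probability tending to one. This proves Theorem~\ref{t2}.\hfill$\square$

\section{Discussion}\label{sec:disc}

\subsubsection*{Amplitudes at a site and support of a state}

The matrix $\psi_a(y)^2$ is doubly stochastic. The increment $\Lambda$ of Ref.~\cite{KAI} and the moments at the root in Ref.~\cite{TM} describe how the weight of one \emph{site} is shared among eigenfunctions. The support set describes how the weight of one \emph{eigenfunction} is shared among sites.

Summed over all sites and all states, the two entropies are equal. On a statistically homogeneous graph one can therefore pass from one to the other. The root of a finite tree is not a typical site, and there the identification fails.

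Theorem~\ref{t1} is thus consistent with the weight of the root being shared among $N^{\Lambda/\ln K}$ states. It shows that each of these states has its own weight concentrated on polylogarithmically many sites.

\subsubsection*{Ergodic transition}

Since $M_\epsilon/N\to0$ for every state in $I$, the finite tree has no ergodic eigenfunctions at any $W>0$. In particular the support set does not become extensive at the RSB value $W_E\approx5.74$ found for $K=2$. The fixed-energy bound (\ref{fixedE}) also shows that the linear growth of entropy reported in Ref.~\cite{MG} cannot be the asymptotic behavior on the tree.

At $W=0$ the radial eigenfunctions have entropy close to $\frac12\ln N$. So the limits $W\to0$ and $N\to\infty$ do not commute, and small weakly disordered trees can look extended.

\subsubsection*{Range of validity}

Theorem~\ref{t1} is insensitive to the boundary condition in the following sense. Its proof is unchanged if the energies on the leaves have a different common density, subject only to the bound $\mathrm{const}/(1+\varepsilon^2)$.

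The theorem makes no statement about random regular graphs, where loops destroy the conditional independence of subtrees. It also does not cover several orbitals per site, for which Lemma~\ref{lL} has no direct analogue and an ergodic regime at the root is predicted \cite{TM,STM}. For box disorder we have excluded arbitrarily small neighborhoods of the two spectral edges. We have not determined the optimal $\kappa$ or the optimal power of $\ln N$.

\section{Conclusion}\label{sec:conc}

On a finite Bethe lattice with one orbital per site, all eigenfunctions in a compact interval inside the spectrum are supported on polylogarithmically many sites. This holds for every branching number and every positive disorder, on both sides of the Anderson transition of the infinite lattice. The largest Shannon entropy is of order $\ln\ln N$. The dimension of the support set is therefore $D_1=0$, and the finite tree has no non-ergodic extended phase in the sense of Section~\ref{sec:supp}.

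\appendix

\section{Comparison with the Cauchy distribution}\label{appA}

We prove Lemma~\ref{lC}. Let $f_h$ be the density of $1/G_u$, so that $p_h(g)=f_h(1/g)/g^2$.

\emph{Upper bound.} By (\ref{rec}), $f_h\le\|F\|_\infty$, and hence $p_h(g)\le C/g^2$.

Suppose that $l$ independent variables have densities at most $C/x^2$. Then their sum has density at most $l^3C/x^2$, because some term must have modulus at least $|x|/l$. Applied to (\ref{rec}), this gives $f_h(x)\le C/x^2$. Therefore $p_h\le C$, and the upper bound follows. The same argument applies to the effective energies $U$, including those at the root.

\emph{Lower bound.} We first show that there is $k$ such that, for all $R,\eta>0$,
\begin{equation}\label{supp}
\inf\big\{\Pb(|G_u-g|<\eta):\ E\in I,\ |g|\le R,\ h(u)\ge k\big\}>0 .
\end{equation}

Set all energies in the top $k$ generations of $T_u$ equal to $\varepsilon\in J$. Set all Green's functions entering these generations from below equal to a real number $t$. Then $G_u$ is the $k$-th iterate of the map $t\mapsto1/(E-\varepsilon-Kt)$. If $E-\varepsilon=2\sqrt K\cos\alpha$ with $0<\alpha<\pi$, this iterate is
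\begin{equation}\label{iter}
K^{-1/2}\big[\cos\alpha-\sin\alpha\,\cot(k\alpha+\beta)\big].
\end{equation}
Here $\beta\in(0,\pi)$ is defined by $\sqrt K\,t=\cos\alpha-\sin\alpha\cot\beta$, and is continuous in $\alpha$.

As $\varepsilon$ ranges over $J$, the angle $\alpha$ covers an interval whose length is bounded below uniformly in $E\in I$. For a large fixed $k$, the phase $k\alpha+\beta$ then sweeps a full interval between consecutive poles of the cotangent. So (\ref{iter}) takes every real value.

Given $(E,t,g)$, choose $\varepsilon\in J$ for which (\ref{iter}) is within $\eta/2$ of $g$ and all intermediate iterates are finite. The second requirement excludes only finitely many $\varepsilon$. At this configuration, $G_u$ is a continuous function of $E$, of the individual energies and of the individual inputs.

By the upper bound, there is $R_0$ such that every $p_h$ gives mass at least $1/2$ to $[-R_0,R_0]$. Cover the compact set of triples with $E\in I$, $|t|\le R_0$ and $|g|\le R$ by finitely many neighborhoods of continuity. We obtain a radius $\rho>0$ and a finite set of values $\varepsilon\in J$ with the following property. For each triple, one of these values guarantees $|G_u-g|<\eta$ whenever all the energies are within $\rho$ of $\varepsilon$ and all the inputs are within $\rho$ of $t$.

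For every $h$, some $t\in[-R_0,R_0]$ satisfies $\int_{t-\rho}^{t+\rho}p_{h-k}\ge c\rho$. The energies and inputs are independent, and their number is fixed. This proves (\ref{supp}).

Now choose $R\ge2$ so that the sum of $E-\varepsilon_u$ and any $K-1$ of the other terms in the denominator of (\ref{rec}) has modulus at most $R/2$ with probability at least $1/2$. By (\ref{supp}) and the lower bound on $F$, we have $f_h\ge c$ on $[-R,R]$ for all $h\ge k+1$. Thus $p_h(g)\ge c/g^2$ for $|g|\ge1/R$.

For $h\ge k+2$ and $|x|\ge R$, single out one child and restrict the remaining sum to $[-R/2,R/2]$. This gives $f_h(x)\ge c/x^2$. Altogether $f_h(x)\ge c/(1+x^2)$, which is equivalent to the claimed bound with $h_0=k+2$.\hfill$\square$

\section{Estimates for the free chain}\label{appB}

We prove Lemma~\ref{lF}. All the $U_i$ have densities bounded above and below by multiples of the standard Cauchy density. For two consecutive steps we may therefore compute with standard Cauchy variables, at the cost of constant factors.

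\emph{Two steps.} Normalize $\Phi_0=(x,y)$ to unit length. Then $\Phi_2=(\varphi_2,\varphi_1)$, where $\varphi_1=U_1x-y$ and $\varphi_2=U_2\varphi_1-x$. Its density is
\begin{equation}\label{q}
P(\Phi_2)=\frac1{\pi^2}\,\frac{|x|}{x^2+(\varphi_1+y)^2}\,\frac{|\varphi_1|}{\varphi_1^2+(\varphi_2+x)^2}.
\end{equation}
Write $\Phi_2=\rho(\cos\theta,\sin\theta)$ with $\rho\in\mathbb R$ and $\theta\in[0,\pi)$. The joint density of $(\rho,\theta)$ is
\begin{equation}\label{polar}
\frac1\pi\,\frac{\rho^2}{x^2+(y+\rho\sin\theta)^2}\,P_\theta(\rho),
\end{equation}
where $P_\theta$ is the Cauchy density with center $-x\cos\theta$ and width $|x|\sin\theta$. We draw three consequences.

(i) The density of $\theta_2$, restricted to the event $r_2\le z$, is at most $C\min(1,z)$. For $z\le1/4$ this follows from (\ref{polar}), whose denominator is then at least $1/4$. Without any restriction, $\cot\theta_2=U_2-1/(U_1-y/x)$ is Cauchy with parameter $i-1/(i-y/x)$. This parameter has imaginary part at least $1$ and modulus at most $2$, so the density of $\theta_2$ is bounded.

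(ii) The density of $\theta_2$, restricted to $r_2\le4$, is at least $cx^2$. Indeed, $P_\theta$ is a Cauchy law whose parameter has modulus $|x|$. Such a law gives mass at least $c$ to $|x|/2\le|\rho|\le2|x|$. On this set the denominator in (\ref{polar}) is at most $9$.

(iii) If $|\Phi_2|\le|x|/2$, then (\ref{q}) lies between two constant multiples of $|\varphi_1|/|x|$.

\emph{Proof of (\ref{Fc}).} By (iii), $P(\Phi)\le C\lambda^{-1}P(\lambda\Phi)$ whenever $2\lambda|\Phi|\le|x|$. The change of variables $\Phi\to\lambda\Phi$ supplies the remaining factor $\lambda^{-2}$.

\emph{Proof of (\ref{Fb}).} The means of $\ln(1+|U_i|)$ are bounded. By Markov's inequality, $r_{\ell-3}\le e^{C\ell}r_0$ with probability at least $1/2$.

Write $\Phi_{\ell-3}=(x',y')$. With probability at least $c$, the next $U$ has modulus in $[1,2]$ and a sign for which $|Ux'-y'|\ge|x'|+|y'|$. Then $r_{\ell-2}\le9r_{\ell-3}$, and the first component of $\Phi_{\ell-2}$ carries at least half of its squared length. Apply (ii) to the last two steps, and choose $B$ large enough.

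\emph{Proof of (\ref{Fa}).} Put $\xi_\ell=\ln[r_\ell/(K^\ell r_0)]$. We first show that $\Ec\,\xi_\ell\ge3\delta\ell-C$.

Let $\mathcal M$ be the product of the matrices (\ref{tm}) along $l$ steps, from a site $v$ down to a site $w$ of height $k\ge h_0$. Its law is the same in the free chain and in the original measure. In the original measure $\Phi(w)=\mathcal M\Phi(v)$, and $\|\mathcal M\|=\|\mathcal M^{-1}\|$ because $\det\mathcal M=1$. Hence
\[
\|\mathcal M\|^2\ge\frac{r(v)}{r(w)}\ge\frac1{1+G_w^2}\,\frac{\varphi(\bar v)^2}{\varphi(\bar w)^2}.
\]
The last ratio is the product of $G^{-2}$ over the $l$ sites from $v$ to $\bar w$. Lemmas~\ref{lC} and \ref{lL} give
\[
\Ex\ln\|\mathcal M\|^2\ge l(\ln K+3\delta)-C .
\]

Take for $\mathcal M$ the last $\ell-2$ steps of the free chain, and let $\theta_*$ be its most expanded direction. Then
\[
|\Phi_\ell|\ge\|\mathcal M\|\,|\Phi_2|\,|\cos(\theta_2-\theta_*)|.
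\]
The angle $\theta_2$ is independent of $\mathcal M$ and has bounded density, by (i). Also $\Ec\ln(r_2/r_0)\ge-C$. This proves the bound on $\Ec\,\xi_\ell$.

Fix $\ell_0$ so that $\Ec\,\xi_{\ell_0}\ge2\delta\ell_0$, for all starting vectors and admissible heights. We have
\[
|\xi_{\ell_0}|\le\ell_0\ln K+2\sum_i\ln(1+|U_i|),
\]
so $\xi_{\ell_0}$ has a uniformly bounded exponential moment of order $1/4$. For a small fixed $s>0$ it follows that
\[
\Ec\,e^{-s\xi_{\ell_0}}\le1-2s\delta\ell_0+Cs^2\le e^{-s\delta\ell_0}.
\]
Iterating over blocks of length $\ell_0$, by the Markov property, gives $\Ec\,e^{-s\xi_\ell}\le Ce^{-s\delta\ell}$ for every $\ell$.

Finally, summing (i) over dyadic ranges of $r_2$ gives $\Ec[\omega(\theta_2)(r_0/r_2)^s]\le C\int\omega$. Use this for the last two steps and the preceding bound for the first $\ell-2$ steps. The result is (\ref{Fa}).\hfill$\square$

\end{document}
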